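# Boundary limits for locally injective quasiregular mappings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Fatou's theorem fails for locally injective quasiregular mappings in every dimension $n\ge 3$. For each $\varepsilon>0$ we construct a bounded quasiregular local diffeomorphism of the unit ball $\mathbb B^n$ whose radial limits exist only on a set of Hausdorff dimension at most $\varepsilon$.

We then find, for every $0<a\le n-1$, the exact growth condition on the multiplicity function, among regular majorants, that forces a bounded quasiregular mapping to have nontangential limits outside a set of $a$-dimensional measure zero. The counterexamples are again locally injective. The case $a=n-1$ answers a question of Li and Villamor [LV] in the negative.

## §1. Introduction.

This paper concerns the boundary behavior of bounded continuous mappings $f\in W^{1,n}_{\rm loc}(\mathbb B^n,\mathbb R^n)$ that satisfy
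$$|Df(x)|^n\le K\,J_f(x)\quad\text{a.e.}\tag{1.1}$$
Such mappings are called $K$-quasiregular. Throughout, $n\ge3$. Matrices carry the Hilbert–Schmidt norm, which changes $K$ only by a dimensional factor.

**Definition 1.2.** The *multiplicity function* of $f$ is $N(f,S)=\sup_w\operatorname{card}(f^{-1}(w)\cap S)$. The *exceptional set* $E(f)$ consists of the points of $\partial\mathbb B^n$ at which $f$ has no nontangential limit.

**Definition 1.3.** A *majorant* is a nonincreasing function $\varphi\colon[1,\infty)\to(0,\infty)$ such that $\varphi(2t)\ge c\,\varphi(t)$ for some $c>0$ and all $t$.

We shall consider the growth conditions
$$N(f,B(0,r))\le C\,(1-r)^{-a}\,\varphi\Big(\log\frac e{1-r}\Big)^n,\qquad 0<r<1.\tag{1.4}$$

In the plane, Fatou's theorem fails for quasiregular mappings because a quasiconformal self-map of the disc can have very singular boundary values [BA], [T]. In space such boundary values are absolutely continuous, and the validity of Fatou's theorem is an old problem; see the introduction of [TX]. Martio and Rickman [MR] obtained limits almost everywhere when $N(f,B(0,r))\le C(1-r)^{-a}$ with $a<n-1$. Under this hypothesis Koskela, Manfredi and Villamor [KMV] proved $\dim_H E(f)\le na/(1+a)$. Li and Villamor [LV] improved the bound to $a$, and asked whether limits still exist almost everywhere when $a=n-1$.

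Locally injective mappings are the natural test for this question, because in space they are rigid. By a theorem of Martio, Rickman and Väisälä [MRV, Theorem 2.3], a locally injective $K$-quasiregular mapping of $\mathbb B^n$ is injective in a ball $B(0,\psi)$ with $\psi=\psi(n,K)>0$. It is therefore injective in every hyperbolic ball of a fixed radius, and a covering argument gives
$$N(f,B(0,r))\le C(n,K)\,(1-r)^{-(n-1)}.\tag{1.5}$$
Rajala [Ra] proved that bounded mappings of this class have radial limits at infinitely many points.

In §2 we record a sufficient condition for the existence of nontangential limits. In §3 we prove three lemmas on immersions, and in §4 we combine them into a general construction. The main results are proved in §5.

**Theorem 5.1.** *For every $n\ge3$ and $\varepsilon>0$ there is a bounded quasiregular $C^\infty$ local diffeomorphism $f\colon\mathbb B^n\to\mathbb R^n$ such that the set of points of $\partial\mathbb B^n$ at which $f$ has a radial limit has Hausdorff dimension at most $\varepsilon$.*

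**Theorem 5.2.** *Let $n\ge3$, $0<a\le n-1$, and let $\varphi$ be a majorant. Then $\mathcal H^a(E(f))=0$ for every bounded quasiregular mapping $f$ satisfying (1.4) if and only if $\int_1^\infty\varphi(t)\,dt<\infty$.*

*If the integral diverges, there is a bounded, locally injective, $K(n,a)$-quasiregular mapping which satisfies (1.4) and has no radial limit on a set of positive $\mathcal H^a$-measure. When $a=n-1$, this set has full measure.*

In view of (1.5), either theorem answers the question of [LV]. Martio and Srebro [MS] constructed locally injective examples for which $\dim_H E(f)$ is arbitrarily close to $n-1$, showing that the bound of [LV] is sharp along a sequence of exponents. Other examples are due to Heinonen and Rickman [HR], Pankka and Wu [PW], and Apanasov [Ap]. None of these is shown to lack limits on a set of positive area.

Our mappings are built layer by layer in a half-space. At each step we attach to the boundary a deep slab pierced by vertical tunnels. A pierced slab can be immersed with great freedom, by the immersion theory of Hirsch, Poénaru and Phillips [P]; the immersed punctured torus that we use is familiar from Kirby's torus trick. This freedom lets us enlarge and move the image. It is absent at the closed ends of the tunnels, but the end of a long tunnel is conformally tiny. Attaching the slab increases the dilatation along the boundary. Corrugations in the manner of Nash [N] and Kuiper [K] bring it back to a dimensional constant before the next step.

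## §2. A Sufficient Condition for Nontangential Limits.

The positive half of Theorem 5.2 follows from a standard argument, for which we claim no novelty; compare [MR], [KMV], [LV] and [Äk].

**Theorem 2.1.** *Let $0<a\le n-1$, and let $\varphi$ be a majorant with $\int_1^\infty\varphi<\infty$. If $f$ is bounded, quasiregular and satisfies (1.4), then $\mathcal H^a(E(f))=0$.*

*Proof.* Suppose not. Since $E(f)$ is a Borel set, Frostman's lemma gives a nonzero finite measure $\mu$ carried by $E(f)$ with $\mu(B(\xi,r))\le r^a$.

Cover $\mathbb B^n$ by balls $B$ such that the balls $2B$ lie in $\mathbb B^n$, have bounded overlap, and have radii comparable to their distances from the sphere. Let $\mathcal B_j$, $j\geq1$, consist of those $B$ whose radius lies in $(2^{-j-1},2^{-j}]$. The coordinates of $f$ are $\mathcal A$-harmonic. The supremum estimate [HKM, Theorem 3.34] and the Poincaré inequality therefore give $(\operatorname{diam}f(B))^n\le C\int_{2B}|Df|^n$. By (1.1), (1.4) and a change of variables,
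$$\sum_{B\in\mathcal B_j}(\operatorname{diam}f(B))^n\le C\,2^{ja}\varphi(j)^n .$$

Fix an aperture, and let $S(B)$ be the set of boundary points whose Stolz cone meets $B$. The sets $S(B)$, $B\in\mathcal B_j$, have bounded overlap and measure at most $C2^{-ja}$. Hölder's inequality yields
$$\sum_{B\in\mathcal B_j}\mu(S(B))\operatorname{diam}f(B)\le C\,2^{ja/n}\varphi(j)\Big(\sum_{B\in\mathcal B_j}\mu(S(B))^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le C\varphi(j).$$
Hence, for $\mu$-a.e. $\xi$, the sum of $\operatorname{diam}f(B)$ over the balls meeting the cone at $\xi$ is finite. At such a point $f$ has a limit within the cone. Using countably many apertures, we obtain $\mu(E(f))=0$, a contradiction. $\square$

## §3. Three Lemmas on Immersions.

From now on $m=n-1$, points are written $z=(x,y)\in\mathbb R^m\times\mathbb R$, and $\mathbb H=\{y>0\}$. *Periodic* means $\mathbb Z^m$-periodic in $x$, and $\mathbb T^m=\mathbb R^m/\mathbb Z^m$.

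**Definition 3.1.** Let $\lambda$ be a positive function. A smooth mapping $V$ into $\mathbb R^n$ is *controlled by* $\lambda$, with constants $C_0,C_1,\dots$, if $J_V\ge\lambda^n/C_0$ and $|D^jV|\le C_j\lambda$ for all $j\ge1$.

The first lemma restores the dilatation on the boundary. The essential point is that $K_0$ does not depend on the $C_j$.

**Lemma 3.2.** *Put $K_0=(4\sqrt n)^n$. Let $\lambda>0$ be smooth on $\mathbb R^m$ with $|D^j\lambda|\le C_j\lambda$. Let $V\colon\mathbb R^m\times[0,1]\to\mathbb R^n$ be controlled by $\lambda(x)$ with constants $C_j$, and let $\tau>0$. Then there is a mapping $V^*$ of the same slab, controlled by $\lambda$ with constants depending only on $n$, $\tau$ and the $C_j$, such that*
$$V^*=V\ \text{ for } y\ge\tfrac12,\qquad |V^*-V|\le\tau\lambda,\qquad |DV^*|^n\le\tfrac12K_0J_{V^*}\ \text{ for }y=0 .$$

*Proof.* Multiplying $\lambda$ by a constant and adjusting $\tau$, we may assume $|DV|\le\lambda/20$. Fix a smooth function $0\le\chi(y)\le1$ that equals $1$ near $0$ and vanishes for $y\ge\frac12$.

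Given linearly independent $\xi,\omega\in\mathbb R^n$, let $c(r)=r\xi+(\sin r)\omega$, and let $s$ be the mean of $|c'|$ over a period. Define $r(t)$ by $r(0)=0$ and $r'=s/|c'(r)|$. Then $r(t+2\pi)=r(t)+2\pi$. Hence
$$\Gamma(\xi,\omega,t)=c(r(t))-t\xi$$
is smooth, $2\pi$-periodic in $t$, and homogeneous of degree one in $(\xi,\omega)$. Moreover,
$$\xi+\partial_t\Gamma=r'\xi+r'(\cos r)\omega,\qquad|\xi+\partial_t\Gamma|=s,\qquad \tfrac2\pi|\omega|-|\xi|\le s\le|\omega|+|\xi| .$$

We define controlled mappings $V_0=V,V_1,\dots,V_m$. Suppose $V_{i-1}$ is given, and let $D_1,\dots,D_n$ be the columns of its derivative. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of $D_1,\dots,D_{i-1}$. Put
$$\xi=\Pi D_i,\qquad\omega=\lambda\,\frac{\Pi D_n}{|\Pi D_n|},\qquad V_i=V_{i-1}+\mu^{-1}\chi(y)\,\Gamma(\xi,\omega,\mu x_i).$$
The pair $(\xi/\lambda,\omega/\lambda)$ stays in a compact set of independent pairs and has bounded derivatives of every order. Up to errors $O(\lambda/\mu)$, passing to $V_i$ therefore changes only the $i$th column, which becomes $D_i+\chi\,\partial_t\Gamma$.

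Both $\xi-D_i$ and $\omega$ are combinations of the other columns. The determinant is thus multiplied by $1-\chi+\chi r'$, which is bounded below by a positive constant. So $V_i$ is controlled if $\mu$ is large enough in terms of the constants of $V_{i-1}$.

Take each $\mu$ so large that $|D_i|\le\lambda/10$ when the $i$th step begins. On $y=0$ the new $i$th column is, up to the error, the sum of $D_i-\xi$ and $\xi+\partial_t\Gamma$. The first vector lies in the span of $D_1,\dots,D_{i-1}$ and has length at most $\lambda/10$. The second is orthogonal to that span and has length between $0.53\lambda$ and $1.1\lambda$. Hence, if the frequencies are large enough, on $y=0$ the first $m$ columns of $DV_m$ have length at most $2\lambda$ and span a parallelepiped of volume at least $(\lambda/2)^m$.

Finally, let $\nu$ be the unit vector that is orthogonal to the first $m$ columns of $DV_m$ and completes them to a positive basis. Put
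$$V^*=V_m+\mu^{-1}\chi(y)\tanh(\mu y)\,(\lambda\nu-\partial_yV_m).$$
Up to $O(\lambda/\mu)$, the first $m$ columns are unchanged, and the last is a convex combination of $\partial_yV_m$ and $\lambda\nu$. Thus $V^*$ is controlled for large $\mu$.

On $y=0$ the first $m$ columns are exactly those of $DV_m$, and the last is $\lambda\nu$. There $|DV^*|\le2\sqrt n\,\lambda$ and $J_{V^*}\ge2^{-m}\lambda^n$, which gives the dilatation bound. Each step moves points by $O(\lambda/\mu)$, so we can also arrange $|V^*-V|\le\tau\lambda$. $\square$

Next we immerse the pierced space. Let
$$X=\{x:\operatorname{dist}(x,\mathbb Z^m)\ge\tfrac18\},\qquad\mathcal W=(X\times\mathbb R)\cup(\mathbb R^m\times[2,\infty)).$$
We use the following case of Phillips' theorem [P]. *If $Z$ is a connected noncompact manifold without boundary and $Y$ is a manifold of the same dimension, then differentiation induces a bijection from the regular homotopy classes of immersions $Z\to Y$ onto the homotopy classes of fibrewise invertible bundle maps $TZ\to TY$.*

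**Lemma 3.3.** *There is a smooth periodic mapping $\alpha\colon X\times(-\infty,0]\to\mathbb R^n$, bounded together with each of its derivatives and with $\inf J_\alpha>0$, that has the following property. For every sufficiently large $\Lambda$ there is a smooth periodic $G\colon\mathcal W\to\mathbb R^n$ such that $G=\Lambda\alpha$ for $y\le0$, $G=(0,y)$ for $y\ge2$, and $(x,y)\mapsto(x,0)+G(x,y)$ has positive Jacobian on $X\times[0,2]$.*

*Proof.* By Phillips' theorem there is an immersion $\beta\colon\mathbb T^m\setminus\{0\}\to\mathbb R^m$ such that $D\beta$ is homotopic in $GL^+(m)$ to the constant matrix $I$. Let $Z\subset\mathbb T^m$ be the complement of the closed ball of radius $1/10$ about $0$. Scale $\beta$ so that $|\beta|\le1$ on $Z$.

Let $c\colon(-\infty,0]\to\mathbb R^2$ be a smooth unit speed curve whose curvature is at most $1/2$ in absolute value. We require that $c(y)=(0,y)$ for $y\ge-1$ and that $c$ runs around a circle for $y\le-2$. Let $c^\perp$ be the unit normal that equals $(1,0)$ for $y\ge-1$. Put
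$$\alpha(x,y)=\big(\beta_1(x),\dots,\beta_{m-1}(x),\ c(y)+\beta_m(x)\,c^\perp(y)\big).$$
Then $J_\alpha\ge\frac12\det D\beta$, and $\alpha=(\beta(x),y)$ for $y\ge-1$.

For large $\Lambda$, the matrices $tI+\Lambda D\beta$, $0\le t\le1$, have positive determinant on $Z$. So $x\mapsto x+\Lambda\beta(x)$ is an immersion $Z\to\mathbb T^m$. It is homotopic to the inclusion, and its derivative is homotopic to $I$. By Phillips' theorem the two immersions are regularly homotopic.

Lifting the homotopy, we obtain periodic functions $P_t$ such that $x+P_t(x)$ is an immersion, $P_1=0$, and $P_0=\Lambda\beta+j$ for some $j\in\mathbb Z^m$. Subtracting $(1-t)j$, we may assume $j=0$. On the compact set $X/\mathbb Z^m$ we may take $P_t$ smooth in $(t,x)$ and independent of $t$ near $0$ and near $1$.

For $0\le y\le2$ put $G(x,y)=(P_{y/2}(x),h(y))$, where $h'>0$, $h(y)=\Lambda y$ near $0$, and $h(y)=y$ near $2$. $\square$

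The last lemma parametrizes a slab with long tunnels. Its constants do not depend on their length.

**Lemma 3.4.** *Let $H\ge1$ and $0<\theta<1/10$, and put $s(x)=(\theta^2+\sum_i\sin^2\pi x_i)^{1/2}$. There is a diffeomorphism $\Psi=(\Psi',\Psi_n)$ of $\mathbb R^n$, equal to the identity for $y\ge5$, such that $\Psi(z)-z$ is periodic and $\Psi(\overline{\mathbb H})\subset\mathcal W$. On the slab $0\le y\le c_1\theta$ it satisfies*
$$|D^j\Psi|\le C_js^{-j},\qquad J_\Psi\ge c\,s^{-n},\qquad|\Psi'-x|+\big|\Psi_n+H\log(s/\theta)\big|\le C .\tag{3.5}$$
*The positive constants $c_1,c,C,C_j$ depend only on $n$, $H$ and $j$.*

*Proof.* Note that $s\approx\theta+\operatorname{dist}(x,\mathbb Z^m)$ and $|D^js|\le C_js^{1-j}$.

Fix smooth plane curves $(R_1,Y_1)$ on $[0,1]$ and $(R_2,Y_2)$ on $[\frac15,\infty)$, with $R_i'\ge0$, $Y_i'\le0$ and $R_i'-Y_i'>0$, as follows. The first equals $(t,3)$ for $t\le\frac15$ and $(\frac14,-H\log t)$ near $t=1$. The second equals $(\frac14,-H\log t)$ near $t=\frac15$ and $(t,0)$ for $t\ge\frac13$. Define
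$$(R,Y)(t)=\begin{cases}(R_1,Y_1)(t/\theta),&0\le t\le\theta,\\ (\frac14,\,-H\log(t/\theta)),&\theta\le t\le\frac15,\\ (R_2(t),\,Y_2(t)+H\log\theta),&t\ge\frac15.\end{cases}$$
Put $\Phi(x)=(R(|x|)\,x/|x|,\,Y(|x|))$ on $[-\frac12,\frac12]^m$, and extend it by $\Phi(x+j)=\Phi(x)+(j,0)$.

The image of $\Phi$ is a horizontal floor from which a capped tunnel rises at each lattice point. Over the complement of $X$ it lies at height $3$, so the closed region above it is contained in $\mathcal W$. Changing $\theta$ changes only the length of the cylindrical parts. The surface therefore has a tubular neighborhood whose radius is independent of $\theta$.

Let $\nu$ be the unit normal pointing into the upper region. In each of the three ranges of $|x|$, the formula shows that $|D^j\Phi|+|D^j\nu|\le C_js^{-j}$, that the singular values of $D\Phi$ are comparable to $1/s$, and that $|Y+H\log(s/\theta)|\le C$. Since $\theta\le s$, for small $c_1$ the mapping
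$$(x,y)\mapsto\Phi(x)+\frac y{s(x)}\,\nu(x),\qquad0\le y\le c_1\theta,$$
is an embedded collar in $\{y<5\}$ that satisfies (3.5).

The profiles $((1-u)t+uR(t),\,uY(t))$, $0\le u\le1$, define an isotopy from $\mathbb T^m\times\{0\}$ to the embedding $\Phi$, within $\mathbb T^m\times(-\infty,5)$. An isotopy of a compact submanifold extends to a compactly supported ambient isotopy. Also, two closed collars on the same side of a compact hypersurface differ by such an ambient isotopy. (See [Hi, Chapter 8] for both facts.) Hence our collar extends to a compactly supported diffeomorphism of $\mathbb T^m\times(-\infty,5)$. Its lift is $\Psi$. $\square$

## §4. Quasiregular Immersions that Follow a Moving Target.

For $p,p'\in\mathbb R^n$ and $\rho,\rho'>0$ put
$$\Delta(p,\rho;p',\rho')=\frac{|p-p'|^2+\rho^2+\rho'^2}{\rho\rho'} .\tag{4.1}$$
This is twice the hyperbolic cosine of the distance in the half-space $\mathbb R^n\times(0,\infty)$. It changes by a bounded factor if $p$ moves by $O(\rho)$, if $p'$ moves by $O(\rho')$, or if $\rho$ or $\rho'$ changes by a bounded factor. Replacing $\rho$ by $\rho/\zeta$, with $\zeta\ge1$, multiplies it by at most $\zeta$. Also $\rho+|p-p'|\le2\rho'\Delta$ and $\rho\ge\rho'/\Delta$.

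Let $b$ be a large integer. The *digits* $d_k(x)\in\{0,\dots,b-1\}^m$ of $x\in\mathbb R^m$ are given by the base $b$ expansion $x=\lfloor x\rfloor+\sum_{k\ge0}d_k(x)b^{-k-1}$. A *cube of level $k$* is a half-open cube of the grid $b^{-k}\mathbb Z^m$. The $k$th *layer* is $\mathcal L_k=\mathbb R^m\times[8b^{-k-1},8b^{-k}]$.

**Definition 4.2.** A *target* is a sequence of numbers $0<\varphi_k\le1$ and continuous mappings $g_k\colon\mathbb R^m\to\mathbb R^n$, $k\ge0$, such that
$$\tfrac12\varphi_k\le\varphi_{k+1}\le\varphi_k,\qquad|g_k|\le1,\qquad|g_{k+1}-g_k|\le\varphi_k,$$
and $|g_k(x)-g_k(x')|\le\varphi_k$ whenever $|x-x'|\le b^{-k}$.

**Theorem 4.3.** *There is a constant $C_*=C_*(n)\ge1$ with the following property. For each integer $b\ge b_0(n)$ there are constants $K$ and $C_b$, and a positive function $q$ on $\{0,\dots,b-1\}^m$, with*
$$\sum_dq(d)\le C_* .$$
*For every target there are a bounded $C^\infty$ $K$-quasiregular mapping $F\colon\mathbb H\to\mathbb R^n$ and Borel functions $\Delta_k\colon\mathbb R^m\to[2,\infty)$ such that $J_F>0$, $y|DF|\le C_b$, $F$ is injective on $\{y\ge8\}$, and:*

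(i) $\Delta_0(x)\le C(1+|x|)^2/\varphi_0$ *and* $\Delta_{k+1}(x)\le q(d_k(x))\,\Delta_k(x)+C_b$;

(ii) $|F(x',y)-g_k(x)|\le C_{b,R}\,\varphi_k\Delta_k(x)$ *whenever* $(x',y)\in\mathcal L_k$ *and* $|x'-x|\le Rb^{-k}$;

(iii) $|F(x,10b^{-k})-F(x,8b^{-k})|\ge c\,\varphi_k/\Delta_k(x)$.

It is crucial that $C_*$ does not depend on $b$. The theorem comes from iterating Lemma 4.5 below. The constants $A\geq1$ and $\eta>0$ in the next definition depend only on $n$ and are fixed in the proof of that lemma.

**Definition 4.4.** A smooth mapping $u\colon\overline{\mathbb H}\to\mathbb R^n$ is *regular* if
$$J_u>0,\qquad|Du|^n\le K_0J_u,\qquad|D^2u|\le\eta|Du|\qquad\text{for }0\le y\le10,$$
and $|u(x,0)|+2A|Du(x,0)|\le4A$ for all $x$.

**Lemma 4.5.** *Let $b\ge b_0(n)$, let $u$ be regular, and let $0<\varphi\le1$. Let $g\colon\mathbb R^m\to\mathbb R^n$ be continuous, with $|g|\le1$ and $|g(x)-g(x')|\le\varphi$ for $|x-x'|\le1$. Then there is a smooth $v\colon\overline{\mathbb H}\to\mathbb R^n$ such that:*

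(a) $v=u$ *for* $y\ge8$;

(b) $|Dv(x,y)|\le C_b|Du(x,0)|$ *and* $J_v(x,y)\ge|Du(x,0)|^n/C_b$ *for* $0\le y\le8$;

(c) $z\mapsto v(z/b)$ *is regular;*

(d) *with $\zeta=1+b\operatorname{dist}(x,\mathbb Z^m)$ and $C=C(n)$,*
$$\Delta\big(v(x,0),b^{-1}|Dv(x,0)|;g(x),\varphi\big)\le C\zeta^{-n}\Delta\big(u(x,0),|Du(x,0)|;g(x),\varphi\big)+Cb .$$

*Proof.* We shall choose $\Lambda$, $A$, $\eta$ and a further constant $Q$, in this order and depending only on $n$. We always take $\eta\le1/A$ and $\eta$ small. Until $\Lambda$ has been chosen, the constants $C,C_j$ are independent of all four. Dependence on $b$ is shown by a subscript.

*Step 1: smoothing.* Let $\psi$ be a smooth radial probability density supported in the unit ball of $\mathbb R^m$. Put
$$p_0=u(\cdot,0)*\psi,\quad M=Du(\cdot,0)*\psi,\quad\rho_0=A|M|,\quad p_1=g*\psi,\quad\rho_1=A\varphi .$$
Then $Dp_0$ consists of the first $m$ columns of $M$. Since $u$ is regular,
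$$|M-Du(x,0)|+|p_0-u(x,0)|\le C\eta|M|,\qquad|D^jM|\le C_j\eta|M|\quad(j\ge1).$$
In particular $\det M\ge c|M|^n$. Also $|p_1|\le1$, $|p_1-g|\le\varphi$ and $|D^jp_1|\le C_j\varphi$ for $j\geq1$.

*Step 2: a path to the target.* Fix a smooth nondecreasing function $\gamma_0$ with $\gamma_0(t)=0$ for $t\le0$ and $\gamma_0(t)=e^t$ for $t\ge1$. Put $\gamma(y)=\gamma_0(-y/A)$ and
$$\ell=\big(|p_0-p_1|^2+\rho_0^2+\rho_1^2\big)^{1/2},\qquad w=\frac{\rho_0\gamma}\ell,\qquad\sigma=\frac w{1+w}.$$
Define functions of $(x,y)$ by
$$p=(1-\sigma)p_0+\sigma p_1,\qquad\rho=(1-\sigma)\rho_0+\sigma\rho_1+\tfrac18\sigma(1-\sigma)\ell .$$
Thus $(p,\rho)=(p_0,\rho_0)$ for $y\ge0$. We claim that
$$|D^jp|+|D^j\rho|\le C_j\,\rho/A\qquad(j\ge1),\tag{4.6}$$
$$|p|+\rho\le4A,\tag{4.7}$$
$$\Delta(p,\rho;p_1,\rho_1)\le C+\frac C{1+\gamma}\,\Delta(p_0,\rho_0;p_1,\rho_1).\tag{4.8}$$

By Step 1, $|D^jp_i|+|D^j\rho_i|\le C_j\rho_i/A$ for $i=0,1$. Hence $|D^j\ell|\le C_j\ell/A$ and $|D^jw|\le C_j(w+\rho_0/\ell)/A$. Since $\rho_0/\ell\le1$, the chain rule gives
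$$|D^j\sigma|\le\frac{C_j}A\,\frac{w+\rho_0/\ell}{(1+w)^2}=\frac{C_j}A\Big(\sigma(1-\sigma)+(1-\sigma)^2\frac{\rho_0}\ell\Big)\le\frac{8C_j\,\rho}{A\,\ell}.$$
As $\rho\le2\ell$, Leibniz' rule now gives (4.6).

Regularity of $u$ gives $|p_0|+\rho_0\le4A$, while $|p_1|+\rho_1\le2A$. So $\ell\le6A$, and
$$|p|+\rho\le(1-\sigma)4A+\sigma\big(2A+\tfrac34A\big).$$
This proves (4.7).

For (4.8), note that $|p-p_1|^2+\rho^2+\rho_1^2\le C\big((1-\sigma)^2\ell^2+\rho_1^2\big)$ and
$$\rho\ge(1-\sigma)^2\big(\rho_0(1+w)+\tfrac18w\ell\big)\ge\tfrac18(1-\sigma)^2\rho_0(1+\gamma).$$
The second inequality bounds $(1-\sigma)^2\ell^2/(\rho\rho_1)$ by the right side of (4.8). If $\sigma\ge\frac12$, then $\rho_1^2/(\rho\rho_1)\le2$. If $\sigma<\frac12$, then $\rho_1\le2(1-\sigma)\ell$, and the previous bound applies. This proves (4.8).

*Step 3: an immersion of $\mathcal W$.* With $G$ from Lemma 3.3, define
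$$U=p+\frac\rho A\,\frac M{|M|}\,G .$$
For $y\le0$ we have $G=\Lambda\alpha$, and (4.6) gives
$$DU=\frac\rho A\Big(\Lambda\frac M{|M|}D\alpha+\mathcal E\Big),\qquad|\mathcal E|\le C\Big(1+\frac\Lambda A\Big).$$
The matrices $(M/|M|)D\alpha$ lie in a compact subset of $GL^+(n)$ that depends only on $n$. So we can fix $\Lambda$ so large that the matrix in parentheses has determinant at least $1$ whenever $A\ge\Lambda$. This also fixes $G$.

Next fix $A\ge\Lambda$ with $A\ge10\sup_{y\le8}|G|$. Then
$$|U-p|\le\rho/10\qquad(y\le8).\tag{4.9}$$
For $0\le y\le8$ we have $U=p_0+MG$, and therefore
$$DU=M\,D\big((x,0)+G\big)+O(\eta|M|).$$
For small $\eta$ the Jacobian here is at least $c|M|^n$.

When $2\le y\le8$, the mapping $U=p_0+yMe_n$ differs from $u$ by $O(\eta|M|)$, and so does its derivative. Use a fixed cutoff function of $y$ to pass from $U$ to $u$ between $y=6$ and $y=7$, and keep the name $U$. Fix $\eta$ so small that this also preserves the bound $J_U\ge c|M|^n$.

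Now $U=u$ for $y\ge7$, and $U$ is controlled by $\rho$ on $\mathcal W\cap\{y\le6\}$. On $\mathcal W\cap\{y\le8\}$ we have $|DU|\le C\rho$ and $J_U\ge c\rho^n$. All these constants depend only on $n$.

*Step 4: tunnels and corrugation.* Let $\theta=Q/b$, where $b>10Q$, and take $\Psi$ from Lemma 3.4 with $H=(n+1)A$. Write $\Phi(x)=\Psi(x,0)$ and
$$\lambda(x)=\frac\theta{s(x)}\,\rho(\Phi(x)).$$
By (3.5) and (4.6), $|D^j\lambda|\le C_j\theta^{-j}\lambda$, and the mapping
$$V(z)=U(\Psi(c_1\theta z)),\qquad0\le y\le1,$$
is controlled by $\lambda(c_1\theta x)$. The constants are independent of $\theta$, hence of $Q$ and $b$.

Apply Lemma 3.2 with $\tau=1/10$, and define
$$v(z)=V^*\big(z/(c_1\theta)\big)\ \ (y\le c_1\theta),\qquad v(z)=U(\Psi(z))\ \ (y\ge c_1\theta).$$
Then $v$ is smooth and (a) holds. On $0\le y\le8$, the quantities $|\Psi(z)-z|$, $|D\Psi|$ and $1/J_\Psi$ are bounded in terms of $n$ and $b$, by periodicity. Since $\log\rho$ is Lipschitz by (4.6), we obtain (b).

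Near the boundary, $v(z/b)=V^*(z/(c_1Q))$. As $V^*$ is controlled, and has dilatation at most $K_0/2$ on $y=0$, this mapping satisfies the first three conditions of Definition 4.4 when $Q$ is large.

From now on evaluate $p$, $\rho$ and $\gamma$ at $\Phi(x)$. By (4.9) and the inequality $\lambda\le\rho$,
$$|v(x,0)-p|\le\frac\rho5,\qquad\delta':=\frac{|Dv(x,0)|}b\approx\frac{\theta\rho}{Q\,s(x)},\tag{4.10}$$
with constants independent of $Q$. Fix $Q$ so large that also $\delta'\le\rho/(4A)$. Then (4.7) gives $|v(x,0)|+2A\delta'\le|p|+\rho\le4A$. This proves (c).

Now that $Q$ is fixed, $s/\theta\approx\zeta$. So $\delta'\approx\rho/\zeta$ by (4.10), and $1+\gamma\approx\zeta^{n+1}$ by (3.5) and the choice of $H$. The horizontal part of $\Phi(x)$ is within a bounded distance of $x$. Hence $\Delta(p_0,\rho_0;p_1,\rho_1)$, evaluated there, is comparable to
$$\Delta_*=\Delta\big(u(x,0),|Du(x,0)|;g(x),\varphi\big).$$
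By (4.8), (4.10) and the properties of (4.1),
$$\Delta\big(v(x,0),\delta';g(x),\varphi\big)\le C\zeta\,\Delta(p,\rho;p_1,\rho_1)\le C\zeta\,\big(1+\zeta^{-n-1}\Delta_*\big).$$
Since $\zeta\le Cb$, this is (d). $\square$

*Proof of Theorem 4.3.* Let $T$ be a sense-preserving Möbius mapping of $\mathbb H$ onto $\mathbb B^n$ with $T(e_n)=0$. On $\overline{\mathbb H}$ we have $|DT|\approx(1+|z|)^{-2}$ and $|D^2T|\le C|DT|$. Hence $u_0(z)=T(z/Q_0)$ is regular for a large $Q_0=Q_0(n)$.

Suppose that $u_k(b^{-k}z)$ is regular. Apply Lemma 4.5 to it, with $g(x)=g_k(b^{-k}x)$ and $\varphi=\varphi_k$, and set $u_{k+1}(z)=v(b^kz)$. By (c) the induction continues. Put
$$\delta_k(x)=b^{-k}|Du_k(x,0)|,\qquad\Delta_k(x)=\Delta\big(u_k(x,0),\delta_k(x);g_k(x),\varphi_k\big).$$

By (a), we can define a smooth mapping $F$ on $\mathbb H$ by setting $F=u_k$ for $y\ge8b^{-k}$. It is a Möbius mapping for $y\ge8$, and it equals $u_{k+1}$ on $\mathcal L_k$. By (b), on $\mathcal L_k$ we have
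$$|DF|\le C_b\,b^k\delta_k(x),\qquad J_F\ge(b^k\delta_k(x))^n/C_b .$$
So $F$ is quasiregular with $K=K(n,b)$.

Regularity gives $\delta_k\le2$ and $|u_k(x,0)|\le4A$. It also shows that $\log\delta_k$ is $\eta b^k$-Lipschitz. Consequently $y|DF|\le C_b$, and
$$|F(x',y)-u_k(x,0)|\le C_{b,R}\,\delta_k(x)$$
under the assumptions of (ii). This proves (ii) and the boundedness of $F$.

On the segment in (iii), $F=u_k$, and $Du_k$ is nearly constant there with dilatation at most $K_0$. The left side of (iii) is thus at least $c\,\delta_k(x)\ge c\,\varphi_k/\Delta_k(x)$.

The bound for $\Delta_0$ is immediate. Replacing $(g_k,\varphi_k)$ by $(g_{k+1},\varphi_{k+1})$ changes (4.1) by a bounded factor. Moreover,
$$1+b\operatorname{dist}(b^kx,\mathbb Z^m)\ge c\,\big(1+\operatorname{dist}(d_k(x),b\mathbb Z^m)\big).$$
So (d) gives (i) with $q(d)=C(n)\,(1+\operatorname{dist}(d,b\mathbb Z^m))^{-n}$. Since $n>m$, the sum of $q$ is bounded independently of $b$. $\square$

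## §5. Locally Injective Mappings without Radial Limits.

We transfer $F$ to the ball by the Möbius mapping $T$ used above. The radius ending at $T(x,0)$ corresponds to a curve whose points near $(x,0)$ have the form $(x+O(y^2),y)$. Since $y|DF|$ is bounded, $F\circ T^{-1}$ has a radial limit at $T(x,0)$ if and only if $F$ has a vertical limit at $x$.

**Theorem 5.1.** *For every $n\ge3$ and $\varepsilon>0$ there is a bounded quasiregular $C^\infty$ local diffeomorphism $f\colon\mathbb B^n\to\mathbb R^n$ such that the set of points of $\partial\mathbb B^n$ at which $f$ has a radial limit has Hausdorff dimension at most $\varepsilon$.*

*Proof.* Choose $b\geq b_0$ with $b^\varepsilon>2C_*$. Apply Theorem 4.3 with $g_k=0$ and $\varphi_k=1$, and let $f=F\circ T^{-1}$.

Suppose $F$ has a vertical limit at $x$. By (iii), $\Delta_k(x)\to\infty$. Since $\min q>0$, property (i) gives $\Delta_{k+1}(x)\le2q(d_k(x))\Delta_k(x)$ for large $k$. Hence $\prod_{l<k}2q(d_l(x))\to\infty$. In particular,
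$$\prod_{l<k}q(d_l(x))\ge2^{-k}\quad\text{for all large }k .$$
This product is constant on cubes of level $k$. Its sum over the cubes of level $k$ in a given unit cube is at most $C_*^k$. So the inequality holds on at most $(2C_*)^k$ of them. Since $\sum_k(2C_*)^kb^{-k\varepsilon}<\infty$, the set of such $x$ has $\mathcal H^\varepsilon$-measure zero. $\square$

For the second theorem we let the target move slowly, and we spread it evenly over a cube in order to keep the multiplicity small.

**Theorem 5.2.** *Let $n\ge3$, $0<a\le n-1$, and let $\varphi$ be a majorant. Then $\mathcal H^a(E(f))=0$ for every bounded quasiregular mapping $f$ satisfying (1.4) if and only if $\int_1^\infty\varphi(t)\,dt<\infty$.*

*If the integral diverges, there is a bounded, locally injective, $K(n,a)$-quasiregular mapping which satisfies (1.4) and has no radial limit on a set of positive $\mathcal H^a$-measure. When $a=n-1$, this set has full measure.*

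*Proof.* By Theorem 2.1, it remains to construct the example when $\int\varphi=\infty$. Constants may now depend on $n$, $a$ and $\varphi$.

*Step 1: the measure and the target.* Replace $\varphi(t)$ by the smaller majorant $\min(\varphi(t),1/t)$. Its integral still diverges, since $\sum_j\min(2^j\varphi(2^j),1)=\infty$. There is $\kappa>0$ such that
$$\varphi(t)\le C(t'/t)^\kappa\varphi(t')\qquad(1\le t\le t').\tag{5.3}$$
Put $\varphi_k=\max_{0\le j\le k}2^{j-k}\varphi(j+1)$. Then $\frac12\varphi_k\le\varphi_{k+1}\le\varphi_k\le1$, and $\varphi_k\approx\varphi(k+1)$ by (5.3). In particular,
$$\varphi_k\to0,\qquad\sum_k\varphi_k=\infty,\qquad\varphi_k\ge c(k+1)^{-\kappa}.$$

Fix $b\ge b_0$ with $b^a\ge2^{m+n}C_*^n$. Choose each $s_k$ to be $\lfloor b^{a/m}\rfloor$ or $\lceil b^{a/m}\rceil$, in such a way that $s_0\cdots s_{k-1}$ stays within a factor $2$ of $b^{ka/m}$.

Let $\mu$ be the probability measure on $[0,1]^m$ for which the digits $d_k$ are independent and uniformly distributed in $\{0,\dots,s_k-1\}^m$. Let $\mathcal C$ be its support. Cubes of level $k$ and positive measure have measure comparable to $b^{-ka}$, so $\mu(B(x,r))\le Cr^a$.

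Let $\mu_j$ be the translate of $\mu$ by $j\in\mathbb Z^m$. If $a=m$, then $\mu$ is Lebesgue measure and we use every $j$. If $a<m$, we use only $j=0$. The choice of $b$ gives
$$\|q(d_k)\|_{L^n(\mu_j)}^n\le s_k^{-m}C_*^n\le2^{-n}.\tag{5.4}$$

There is a Hölder continuous curve $h\colon[0,1]\to[0,1]^n$ that carries Lebesgue measure to Lebesgue measure, namely Peano's curve [Mi]. The distribution function $\Xi$ of $x_1$ under $\mu$ is Hölder continuous. Put $P(x)=h(\Xi(x_1))$ for $0\le x_1\le1$, and extend $P$ to be even and $2$-periodic in $x_1$. Then $P$ is Hölder continuous on $\mathbb R^m$, and it carries each $\mu_j$ in use to Lebesgue measure on $[0,1]^n$.

Since $\sum\varphi_k=\infty$, there are $t_k\in[0,\frac12]$, with $|t_{k+1}-t_k|\le\varphi_k$, that take each of the values $0$ and $\frac12$ infinitely often. As $\varphi_k$ decays at most polynomially,
$$g_k=\tau P+t_ke_1$$
defines a target when $\tau>0$ is small. Let $F$ be given by Theorem 4.3. Its dilatation is bounded in terms of $n$ and $a$.

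*Step 2: nonexistence of limits.* Iterating (i) gives
$$\Delta_k\le\Delta_0\prod_{l<k}q(d_l)+C_b\sum_{i<k}\ \prod_{i<l<k}q(d_l).$$
Let $k'=\lfloor k/2\rfloor$. Write the right side as $Z_k+Z_k'$, where $Z_k$ collects the terms of the sum with $i\ge k'$. Then $Z_k$ depends only on the digits $d_l$ with $l>k'$. By independence, (5.4) and Minkowski's inequality,
$$\|Z_k\|_{L^n(\mu_j)}\le C,\qquad\|Z_k'\|_{L^n(\mu_j)}\le C\,2^{-k/2}(1+|j|)^2.\tag{5.5}$$

Hence $\varphi_k\Delta_k\to0$ in $L^n(\mu_j)$. By Fatou's lemma, for $\mu_j$-a.e. $x$ the lower limit of $\varphi_k\Delta_k(x)$ is zero along the indices with $t_k=0$, and also along those with $t_k=\frac12$. By (ii), the points $F(x,8b^{-k})$ then accumulate both at $\tau P(x)$ and at $\tau P(x)+\frac12e_1$. So $F$ has no vertical limit at $\mu_j$-a.e. point.

*Step 3: counting preimages in a layer.* For a cube $I$ of level $k$ with $\mu_j(I)>0$, let
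$$B_I=\{(x',y)\in\mathcal L_k:\operatorname{dist}(x',I)\le8b^{-k}\}.$$
Let $\Omega_{j,k}$ be the union of these boxes. We claim that
$$N(F,\Omega_{j,k})\le C\,b^{ka}\varphi_k^n\,(1+|j|)^{1/2}.\tag{5.6}$$

The boxes have bounded hyperbolic diameter, so $N(F,B_I)\le C$ by the theorem of [MRV] quoted in §1. If $w\in F(B_I)$, then (ii) gives $|g_k-w|\le C\varphi_k\Delta_k$ on all of $I$. The number of preimages of $w$ in $\Omega_{j,k}$ is therefore at most
$$C\,b^{ka}\,\mu_j\big(\{|g_k-w|\le C\varphi_k(Z_k+Z_k')\}\big).$$
By (5.5), and since $\min(1,t)\le t^{1/4}$,
$$\mu_j(\{Z_k'>1\})\le C\,2^{-k/8}(1+|j|)^{1/2}\le C\varphi_k^n(1+|j|)^{1/2}.$$

It remains to consider the set where $|g_k-w|\le C\varphi_k(1+Z_k)$. Let $x^*$ be the lower corner of the cube of level $k'$ that contains $x$. Hölder continuity gives $|g_k(x)-g_k(x^*)|\le C\varphi_k$. Since $P$ is uniformly distributed, for every $R\ge1$ we have
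$$\mu_j\big(\{x:|g_k(x^*)-w|\le R\varphi_k\}\big)\le C(R\varphi_k)^n .$$
The variables $x^*$ and $Z_k$ are independent. Conditioning on $Z_k$, we find that the set in question has measure at most
$$C\varphi_k^n\,\|1+Z_k\|^n_{L^n(\mu_j)}\le C\varphi_k^n .$$
This proves (5.6).

*Step 4: conclusion.* Put $\Theta(t)=t^a\varphi(\log et)^n$ for $t\ge1$. By (5.3), $\Theta$ is bounded below, and
$$\sum_{b^k\le t}b^{ka}\varphi_k^n\le C\Theta(t),\qquad\Theta(t/D)\le C\,\Theta(t)\,D^{-a}(\log eD)^{n\kappa}\quad(1\le D\le t).$$
Recall that $1-|T(x,y)|^2=4y/(|x|^2+(1+y)^2)$, and that $F$ is injective on $\{y\ge8\}$. Given $0<r<1$, let $t=C/(1-r)$ with $C$ large.

Suppose first that $a=m$, and let $f=F\circ T^{-1}$. The sets $\Omega_{j,k}$ cover $\{0<y\le8\}$. If $T(\Omega_{j,k})$ meets $B(0,r)$, then $b^k\le t/(1+|j|)^2$. By (5.6),
$$N(f,B(0,r))\le1+C\,\Theta(t)\sum_{j\in\mathbb Z^m}(1+|j|)^{\frac12-2m}\big(\log(e+|j|)\big)^{n\kappa}\le C\,\Theta(t).$$
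This is (1.4). By Step 2, $f$ has radial limits almost nowhere.

Suppose now that $a<m$. The mapping $S(x,y)=(x,\,y+\operatorname{dist}(x,\mathcal C))$ is a sense-preserving bi-Lipschitz embedding of $\mathbb H$ into itself. Hence $f=F\circ S\circ T^{-1}$ is bounded, locally injective and $K(n,a)$-quasiregular.

We have $S(\mathbb H)\cap\mathcal L_k\subset\Omega_{0,k}$, and $S$ does not decrease heights. Only the layers with $b^k\le t$ therefore meet $S(T^{-1}(B(0,r)))$, and (5.6) gives $N(f,B(0,r))\le C\Theta(t)$.

If $x\in\mathcal C$, then $S$ moves the points $(x+O(y^2),y)$ by $O(y^2)$. So by Step 2, $f$ has no radial limit at $T(x,0)$ for $\mu$-a.e. $x$. Since $\mu(B(x,r))\le Cr^a$, these points form a set of positive $\mathcal H^a$-measure. $\square$

**Remarks 5.7.**

1) Consider the logarithmic scale of [LV, (3.3)],
$$N(f,B(0,r))\le C(1-r)^{-(n-1)}\Big(\log\frac e{1-r}\Big)^{-\beta},\qquad\beta\ge0 .$$
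By Theorem 5.2, this condition implies Fatou's theorem for bounded quasiregular mappings exactly when $\beta>n$. The answer is the same for locally injective ones. Taking $\varphi\equiv1$ shows that the bound $\dim_HE(f)\le a$ of [LV] is attained, with positive $\mathcal H^a$-measure, for every $0<a<n-1$.

2) The uniqueness theorem of F. and M. Riesz also fails for locally injective mappings. Take $g_k=0$ and $\varphi_k=2^{-k}$, with $b$ as above for $a=m$. By (5.5), $\sum_k\varphi_k\Delta_k<\infty$ almost everywhere. Then (ii) shows that the bounded quasiregular local diffeomorphism $F\circ T^{-1}$ has nontangential limit $0$ almost everywhere.

3) In the proof of Theorem 5.1, for $x$ outside a set of dimension at most $\varepsilon$, the sequence $\Delta_k(x)$ has a bounded subsequence. Along it, $F$ is nearly affine on the ball $B((x,9b^{-k}),b^{-k})$, with $\delta_k(x)$ bounded below. Hence no coordinate of $f$ has a nontangential limit at $T(x,0)$. The coordinates are thus bounded $\mathcal A$-harmonic functions without critical points whose nontangential limits exist only on a set of dimension at most $\varepsilon$.

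4) The dilatation in Theorem 5.1 depends on $\varepsilon$. We have not determined the optimal dependence.
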